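\documentclass[a4paper,reqno,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,url}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SDR}{\mathit{SDR}}
\newcommand{\tl}{\vartriangleleft}
\newcommand{\tlq}{\trianglelefteq}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\depth}{depth}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A MONOMIAL BASIS OF THE SUPER-DIAGONAL COINVARIANTS\\ OF THE SYMMETRIC GROUP}
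\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\SDR_n$ be the coinvariant ring of the symmetric group $S_n$ acting on two sets of commuting variables and one set of anticommuting variables. We prove the conjecture of Haglund and Sergel that an explicit set of monomials, defined by schedule numbers, is a basis of $\SDR_n$. The result holds over every field of characteristic $0$ or greater than $n$. The proof constructs a filtering basis in a resolution of $\SDR_n$. It uses neither Hilbert schemes nor Macdonald polynomials, and it does not require the dimension to be known in advance.
\end{abstract}

\maketitle

\section*{\bf Introduction}

Let $\F$ be a field in which $n!\ne0$, and let
\[
R=\F[x_1,\dots,x_n,y_1,\dots,y_n]\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_n).
\]
The group $S_n$ acts on $R$ by permuting the triples $z_j=(x_j,y_j,\theta_j)$. Denote by $I$ the ideal generated by the invariants without constant term. The quotient
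\[
\SDR_n:=R/I
\]
is called the \emph{ring of super-diagonal coinvariants}. It is graded by the degrees in $x$, $y$ and $\theta$.

The part of $\SDR_n$ of degree $0$ in $\theta$ is the ring of diagonal coinvariants. For $\F=\mathbb{C}$, M.~Haiman \cite{H2} proved that its dimension is $(n+1)^{n-1}$. A formula for its Hilbert series was conjectured by J.~Haglund and N.~Loehr \cite{HL} and proved by E.~Carlsson and A.~Mellit \cite{CM}. Using affine Springer fibers together with Haiman's theorem, E.~Carlsson and A.~Oblomkov \cite{CO} found a monomial basis that realizes this formula.

The part of degree $0$ in $y$ is the ring of superspace coinvariants. Its Hilbert series was computed by B.~Rhoades and A.~Wilson \cite{RW}. A monomial basis was conjectured by B.~Sagan and J.~Swanson \cite{SS} and established in \cite{ACKMR} by means of hyperplane arrangements.

The whole ring was introduced by M.~Zabrocki \cite{Z}, who conjectured that its character is given by the symmetric functions of the Delta conjecture \cite{HRW}. J.~Haglund and E.~Sergel \cite{HS} then attached \emph{schedule numbers} $w_1,\dots,w_n$ to each permutation $\tau$ with a set $J$ of marked letters. They conjectured that the monomials
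\begin{equation}\label{HSbasis}
x_1^{b_1}\cdots x_n^{b_n}\prod_{i:\ \tau_i>\tau_{i+1}}y_{\tau_1}\cdots y_{\tau_i}\ \prod_{j\in J}\theta_j,
\qquad 0\le b_j<w_j,
\end{equation}
form a basis of $\SDR_n$. The sign component of $\SDR_n$ was determined recently in \cite{GLM}, where this basis is still listed as conjectural.

In this article I prove the Haglund--Sergel conjecture (Theorem \ref{main}). More precisely, I construct a filtration of $\SDR_n$ whose quotients are explicit complete intersections in the variables $x$, one for each marked permutation with positive schedule numbers. The bases of \cite{CO} and \cite{ACKMR} come out as special cases, and the proof does not use them. The filtration is not $S_n$-invariant, and I do not compute the character.

The method resembles that of \emph{filtering bases}, which F.~V.~Weinstein \cite{W93,W} developed for the cohomology of Lie algebras of vector fields on the line. In \cite{W}, cochains are indexed by marked partitions, and these are ordered compatibly with unions. Relations between two parts give one half of a basis theorem, and a counting identity gives the other half. In the resulting basis the differential splits into elementary blocks.

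I use the same name for a basis of a complex $K_*$ with $H_0(K)=\SDR_n$. The elementary blocks here are the complexes of L.~Solomon and H.~Terao \cite{ST} for certain chordal graphs. A counting identity also appears, but it has to be checked only for at most three indices. A depth argument, of the kind that goes back to G.~Horrocks \cite{Ho} and was used for arrangements by M.~Yoshinaga \cite{Y}, then gives the general case.

Several ingredients have predecessors. Modules defined by congruences along the diagonals appear in \cite{H1,K,GH}. Our order is a variant of the descent order of \cite{CO}. Solomon--Terao algebras \cite{AMMN} were first applied to superspace coinvariants in \cite{ACKMR}. Twisted logarithmic complexes are used by V.~Dotsenko \cite{D} for a deformation of the classical coinvariants.

The complex $K_*$ is defined in \S\ref{complex}. Marked sequences, their order and their graphs are the subject of \S\ref{marked}.

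In \S\ref{graph}, I compute the homology of the complex attached to a chordal graph.

The filtering basis of $K_*$ is constructed in \S\ref{basis} (Theorem \ref{filter}).

In \S\ref{homology}, I use it to compute $H_*(K)$ and to prove the conjecture. Special cases are discussed in \S\ref{special}.
\smallskip

\noindent\textbf{Notation:}
\smallskip

$[i,j]$ is the set of integers from $i$ to $j$, and $[m]_q:=1+q+\dots+q^{m-1}$.\vspace{1mm}

$S:=\F[x_1,\dots,x_n]$. We put $x_0=y_0=\theta_0=0$.\vspace{1mm}

$\p_{ij}\subset R$ is the ideal generated by $x_i-x_j$, $y_i-y_j$, $\theta_i-\theta_j$, where $i,j\in[0,n]$.\vspace{1mm}

$A:=\F[x,y]\otimes\bigwedge(\theta)$, and $\m\subset A$ is the ideal generated by $x,y,\theta$.\vspace{1mm}

$\Lambda:=\bigwedge(e_1,\dots,e_n)$.\vspace{1mm}

In Hilbert series, $q,t,u,s$ record the degrees in $x,y,\theta,e$, respectively.\vspace{1mm}

$g:=\dfrac{1+u}{1-t}$ and $h:=\dfrac{g}{1-q}=\Hilb A$.

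\section{\bf The complex $K_*$}\label{complex}

Consider the algebra $R\otimes\Lambda$, in which the $e_j$ commute with $R$. For $j\in[1,n]$, let $\partial_j$ be the $R$-linear contraction $\partial/\partial e_j$. It is an odd derivation with respect to the degree in $e$. Put
\[
\partial_0:=0,\qquad d:=\partial_1+\dots+\partial_n.
\]
For a nonempty set $B\subset[0,n]$, let $R_B$, $S_B$, $\Lambda_B$ be the subalgebras of $R$, $S$, $\Lambda$ generated by the variables with indices in $B\smallsetminus\{0\}$.

\begin{definition}
Set
\[
K(B):=\bigl\{\omega\in R_B\otimes\Lambda_B\ :\ (\partial_i-\partial_j)\,\omega\in\p_{ij}\otimes\Lambda\ \text{ for all }i,j\in B\bigr\},
\]
and $K:=K([0,n])$. The component of $K$ of degree $k$ in $e$ is denoted by $K_k$.
\end{definition}

Since $d$ is $R$-linear and anticommutes with all $\partial_j$, we obtain a complex
\[
0\longleftarrow K_0=R\overset{d}\longleftarrow K_1\overset{d}\longleftarrow\cdots\overset{d}\longleftarrow K_n\longleftarrow0.
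\]

\begin{lemma}\label{H0}
We have $dK_1=I$. Thus $H_0(K)=\SDR_n$.
\end{lemma}

\begin{proof}
First recall why $I$ is generated by the power sums $P_\varphi=\sum_{l=1}^n\varphi(z_l)$, where $\varphi\in\m$. Since $n!\neq0$, an invariant without constant term is a linear combination of sums
$\sum\varphi_1(z_{l_1})\cdots\varphi_r(z_{l_r})$ over distinct indices, with $r\ge1$ and monomials $\varphi_i\in\m$. Such a sum differs from $P_{\varphi_1}\cdots P_{\varphi_r}$ by a combination of similar sums with fewer factors. Induction on $r$ applies.

The elements $\sum_l\varphi(z_l)e_l$ lie in $K_1$, and $d$ sends them to $P_\varphi$. It remains to show that the $R$-module $K_1'$ they generate is all of $K_1$.

Let $\omega=\sum_{l\ge j}f_le_l\in K_1$. Then $f_j\in\p_{0j}\cap\p_{1j}\cap\dots\cap\p_{j-1,j}$. The generators of these $j$ ideals are distinct members of one system of linear coordinates. Hence the intersection of the ideals is their product, and $f_j$ is a sum of terms $\Phi(z_j)$, where
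\[
\Phi(z)=f\prod_{i=0}^{j-1}\bigl(\lambda_i(z)-\lambda_i(z_i)\bigr),\qquad f\in R,\quad\lambda_i\in\{x,y,\theta\}.
\]
The polynomial $\Phi$ vanishes at $z_0=0$, so $\sum_l\Phi(z_l)e_l\in K_1'$. It also vanishes at $z_1,\dots,z_{j-1}$. Subtracting these elements from $\omega$, we remove $f_j$ and create no earlier terms. Descending induction on $j$ gives $\omega\in K_1'$.
\end{proof}

\begin{lemma}\label{smallK}
Put $c_B=1$ if $0\in B$, and $c_B=h(1+s)$ if $0\notin B$. Then
\[
\frac{\Hilb K(B)}{c_B}=
\begin{cases}
1&\text{if $|B|=1$},\\
h+(h-1)s&\text{if $|B|=2$},\\
h^2+(2h^2-3h+1)s+(h^2-3h+2+q+t+u)s^2&\text{if $|B|=3$}.
\end{cases}
\]
\end{lemma}

\begin{proof}
Suppose that $0\notin B$, and choose $i\in B$. Take as new generators $z_i$, $\sum_{j\in B}e_j$, and the $z_j-z_i$, $e_j$ with $j\in B\smallsetminus\{i\}$. The contraction with respect to the new generator $e_j$ is $\partial_j-\partial_i$. So $K(B)$ is the tensor product of $A\otimes\bigwedge(e)$ and the analogous space in which $i$ is replaced by $0$. This accounts for the factor $c_B$.

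For $B=\{0\}$ there is nothing to prove, and $K(\{0,1\})=A\oplus\m e_1$.

Let $B=\{0,1,2\}$. The component of degree $0$ is $A\otimes A$. The component of degree $1$ consists of the elements $f_1e_1+f_2e_2$ with $f_1\in\p_{01}$, $f_2\in\p_{02}$ and $f_1-f_2\in\p_{12}$. Every $f_1\in\m\otimes A$ occurs, with $f_2=f_1(z_2,z_2)$. If $f_1=0$, then $f_2$ runs over $\p_{02}\cap\p_{12}$ in $R_B$, which is isomorphic to $\m\otimes\m$. The series is therefore $h(h-1)+(h-1)^2$.

The component of degree $2$ consists of the $fe_1e_2$ with $f\in\p_{01}\cap\p_{02}\cap\p_{12}$. These $f$ form the kernel of the multiplication $\m\otimes\m\to\m^2$, whose series is $(h-1)^2-(h-1-q-t-u)$.
\end{proof}

\section{\bf Marked sequences}\label{marked}

\begin{definition}
A \emph{marked sequence on $B$} is a pair $\alpha=\langle a;J\rangle$, where $a=(a_j)$ is a family of nonnegative integers indexed by $B\smallsetminus\{0\}$, and $J\subset B\smallsetminus\{0\}$. The indices in $J$ are called \emph{marked}. Put $|a|=\sum a_j$ and
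\[
m_\alpha:=\prod_jy_j^{a_j}\prod_{j\in J}\theta_j,
\]
with the $\theta_j$ in increasing order. If $B$ is not mentioned, then $B=[0,n]$.
\end{definition}

The monomials $m_\alpha$ form a basis of $R_B$ over $S_B$.

\begin{definition}
The \emph{positions} of the indices are
\[
p_0:=0,\qquad p_j:=(n+1)(a_j+1)-j\quad\text{for $j\ne0$}.
\]
The \emph{weight} of $\alpha$ is
\[
\|\alpha\|:=\sum_{j\notin J,\ j\ne0}2^{2p_j}+\sum_{j\in J}2^{2p_j+1}.
\]
We write $\beta\tl\alpha$ if $\|\beta\|<\|\alpha\|$.
\end{definition}

The positions are distinct modulo $n+1$, so $\alpha$ can be read off from the binary expansion of $\|\alpha\|$. Hence $\tl$ is a total order in which every element has finitely many predecessors. The weight is a sum over the indices, which gives the following compatibility with unions.

\begin{lemma}\label{union}
Let $[0,n]=B_1\sqcup\dots\sqcup B_r$. If $\beta|_{B_i}\tlq\alpha|_{B_i}$ for all $i$, then $\beta\tlq\alpha$.
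\end{lemma}

\begin{definition}
The \emph{graph $\Gamma_\alpha$} has vertex set $B$. Two vertices $i,j$ with $p_i<p_j$ are joined if and only if $p_j-p_i\le n$ and $j\notin J$.
\end{definition}

The graph of a restriction $\alpha|_{B'}$ is the subgraph of $\Gamma_\alpha$ induced on $B'$. The next lemma explains the choice of edges.

\begin{lemma}\label{edge}
Let $i,j$ be joined in $\Gamma_\alpha$, with $p_i<p_j$, and let $\sigma$ be the substitution $z_j\mapsto z_i$. Then $\sigma(m_\alpha)\neq0$. If $\beta\ne\alpha$ and $\sigma(m_\beta)=\pm\sigma(m_\alpha)$, then $\alpha\tl\beta$.
\end{lemma}

\begin{proof}
If $i=0$, then $a_j=0$ and $j\notin J$. So $\sigma$ fixes $m_\alpha$, and it fixes or kills every other $m_\beta$.

Let $i\ne0$. Since $j\notin J$, we have $\sigma(m_\alpha)\ne0$. The sequence $\beta$ agrees with $\alpha$ outside $\{i,j\}$. On $\{i,j\}$ it has the same sum of entries and the same number of marks.

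If the entries of $\beta$ differ from those of $\alpha$, then one of them has increased. The corresponding position of $\beta$ is at least $p_i+n+1>p_j$. If the entries are the same, then a mark has moved from $i$ to $j$. In both cases $i,j$ contribute at least $2^{2p_j+1}$ to $\|\beta\|$. Their contribution to $\|\alpha\|$ is at most $2^{2p_j}+2^{2p_i+1}$, which is smaller.
\end{proof}

\begin{definition}
Let $\Gamma$ be a graph on $B$ with a linear ordering of its vertices. Denote by $N(j)$ the set of neighbors of $j$ that precede $j$. The ordering is \emph{admissible} if the vertices of each set $N(j)$ are pairwise adjacent, and $0$ comes first whenever $0\in B$.
\end{definition}

The \emph{standard ordering} of $\Gamma_\alpha$ lists first the unmarked vertices by increasing position, and then the marked vertices in any order. For this ordering,
\[
N(j)=
\begin{cases}
\{i\in B\smallsetminus J:\ 0<p_j-p_i\le n\}&\text{if $j\notin J$},\\
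\{i\in B\smallsetminus J:\ 0<p_i-p_j\le n\}&\text{if $j\in J$}.
\end{cases}
\]
In either case $N(j)$ consists of unmarked vertices whose positions differ by less than $n$. So the standard ordering is admissible.

\begin{definition}
Let $B=[0,n]$. The \emph{schedule numbers} of $\alpha$ are $w_j(\alpha):=|N(j)|$ for the standard ordering, where $j\in[1,n]$. We call $\alpha$ \emph{dense} if all of them are positive.
\end{definition}

Explicitly, with $i$ running over $[1,n]\smallsetminus J$, we have
\begin{equation}\label{schedule}
w_j=
\begin{cases}
\#\{i>j:a_i=a_j\}+1&\text{if $j\notin J$, $a_j=0$},\\
\#\{i>j:a_i=a_j\}+\#\{i<j:a_i=a_j-1\}&\text{if $j\notin J$, $a_j>0$},\\
\#\{i<j:a_i=a_j\}+\#\{i>j:a_i=a_j+1\}&\text{if $j\in J$}.
\end{cases}
\end{equation}

If $\alpha$ is dense, then $\Gamma_\alpha$ is connected, so consecutive positions differ by at most $n$. List $1,\dots,n$ by decreasing position as $\tau_1,\dots,\tau_n$. Then $a_{\tau_n}=0$, and $a_{\tau_i}-a_{\tau_{i+1}}$ is $1$ if $\tau_i>\tau_{i+1}$ and $0$ otherwise. In other words,
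\begin{equation}\label{descent}
\prod_jy_j^{a_j}=\prod_{i:\ \tau_i>\tau_{i+1}}y_{\tau_1}\cdots y_{\tau_i}.
\end{equation}
Conversely, a permutation $\tau$ determines $a$ by \eqref{descent}, and its letters are then listed by decreasing position. The sets $\{j:a_j=k\}$ are the increasing runs of $\tau$, counted from the right.

Thus the dense marked sequences are the marked permutations $(\tau,J)$ with positive schedule numbers, and \eqref{schedule} is the definition of the numbers $w_j$ in \eqref{HSbasis}. (In \cite{HS} these marked permutations are indexed by ordered set partitions.)

\begin{lemma}\label{count}
Put $\kappa=1$ if $0\in B$, and $\kappa=g$ if $0\notin B$. Let $\kappa M_k$ be the sum of $t^{|a|}u^{|J|}$ over the marked sequences on $B$ whose graph has exactly $k$ edges. If $|B|=2$, then $M_1=1$ and $M_0=g-1$. If $|B|=3$, then
\[
M_3=1,\quad M_2=t+u,\quad M_1=3g-3-2(t+u),\quad M_0=g^2-3g+2+t+u.
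\]
\end{lemma}

\begin{proof}
Let $b=|B|$. Consider the nonnegative integers that are congruent modulo $n+1$ to $-j$ for some $j\in B$. Number them $0,1,2,\dots$ in increasing order, and replace each position by its number.

Then $a$ becomes a set of nonnegative integers $r_1<\dots<r_b$ that are distinct modulo $b$. The only further restriction is $r_1=0$ when $0\in B$. We have $b|a|=\sum r_i-\binom b2$. Two positions differ by at most $n$ exactly when their numbers differ by less than $b$. A mark on the vertex with number $r_1$ does not affect the graph. Summing $t^{r_1}$ over $r_1$ and over this mark gives the factor $\kappa$.

Let $b=2$. There is an edge exactly when the numbers are $(r,r+1)$ and the second vertex is unmarked. Here $|a|=r$, so $M_1=1$. Also $M_0+M_1=g$.

Let $b=3$. A graph with at least two edges is connected, so the numbers are $(r,r+1,r+2)$ or $(r,r+2,r+4)$, and the third vertex is unmarked. In the first case $|a|=r$. There are three edges if the second vertex is unmarked, and two if it is marked. In the second case $|a|=r+1$ and the second vertex must be unmarked; there are two edges. Hence $M_3=1$ and $M_2=t+u$.

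Counting all marked sequences gives $\sum M_k=g^2$. The case $b=2$, applied to each of the three pairs, gives $\sum kM_k=3g$. These equations determine $M_1$ and $M_0$.
\end{proof}

\section{\bf The complex $D_*(\Gamma)$ of a graph}\label{graph}

In this section $\Gamma$ is a graph on $B$ with a fixed admissible ordering.

\begin{definition}
Set
\[
D(\Gamma):=\bigl\{\omega\in S_B\otimes\Lambda_B:\ (\partial_i-\partial_j)\,\omega\ \text{is divisible by $x_i-x_j$ for each edge $\{i,j\}$}\bigr\}.
\]
\end{definition}

This is a subalgebra of $S_B\otimes\Lambda_B$, and it is preserved by $d$. For $j\in B\smallsetminus\{0\}$, let $C_j$ be the connected component of $j$ in the graph obtained from $\Gamma$ by deleting the vertices of $N(j)$.

No vertex of $C_j$ precedes $j$. Otherwise, take a shortest path in $C_j$ from $j$ to an earlier vertex. It has interior vertices, and all of them come after $j$. The two path-neighbors of the latest interior vertex are adjacent, so the path can be shortened, a contradiction. In particular $0\notin C_j$. Put
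\[
F_j(X):=\prod_{i\in N(j)}(X-x_i),\qquad\eta_j:=\sum_{l\in C_j}F_j(x_l)\,e_l.
\]
For $T\subset B\smallsetminus\{0\}$, put $e_T=\prod_{j\in T}e_j$, $\eta_T=\prod_{j\in T}\eta_j$ and $\Delta_T=\prod_{j\in T}F_j(x_j)$. Order the sets $T$ by the value of $\sum_{j\in T}2^{\nu(j)}$, where $\nu(j)$ is the place of $j$ in the ordering. The \emph{lowest term} of $\sum\omega_Te_T$ is the nonzero term with the least $T$.

The next lemma is a form of the known freeness of chordal graphic arrangements; compare \cite{SuT}.

\begin{lemma}\label{free}
The element $\eta_T$ lies in $D(\Gamma)$ and has lowest term $\Delta_Te_T$. If $\omega\in D(\Gamma)$ has lowest term $fe_T$, then $\Delta_T$ divides $f$. Consequently the $\eta_T$ form a basis of $D(\Gamma)$ over $S_B$, and
\[
\Hilb D(\Gamma)=\prod_{j\in B\smallsetminus\{0\}}\frac{1+q^{|N(j)|}s}{1-q}.
\]
\end{lemma}

\begin{proof}
Let $\{l,l'\}$ be an edge. If neither end is in $C_j$, then $(\partial_l-\partial_{l'})\eta_j=0$. Otherwise each end lies in $C_j$ or in $N(j)$. Since $F_j(x_i)=0$ for $i\in N(j)$, we get $(\partial_l-\partial_{l'})\eta_j=F_j(x_l)-F_j(x_{l'})$. Hence $\eta_j\in D(\Gamma)$. Since $j$ is the first vertex of $C_j$, the lowest term of $\eta_T$ is as stated.

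Let $j\in T$ and $i\in N(j)$. The coefficient of $e_{T\smallsetminus\{j\}}$ in $\partial_i\omega$ is zero. This is clear if $i=0$ or $i\in T$; otherwise it holds because the set obtained from $T$ by replacing $j$ with $i$ is lower than $T$. So the coefficient of $e_{T\smallsetminus\{j\}}$ in $(\partial_j-\partial_i)\omega$ is $\pm f$, and $x_j-x_i$ divides $f$. These linear forms are pairwise non-proportional, so their product $\Delta_T$ divides $f$.
\end{proof}

\begin{proposition}\label{box}
Let $B=[0,n]$ and $w_j=|N(j)|$. Then $H_k(D(\Gamma))=0$ for $k>0$, and
\[
H_0(D(\Gamma))=S/(f_1,\dots,f_n),\qquad\text{where}\quad f_j=\sum_{l\in C_j}\ \prod_{i\in N(j)}(x_l-x_i).
\]
The monomials $x_1^{b_1}\cdots x_n^{b_n}$ with $0\le b_j<w_j$ form a basis of this space.
\end{proposition}

\begin{proof}
We may assume that $\F$ is algebraically closed. By Lemma \ref{free}, $D(\Gamma)$ is the Koszul complex of the polynomials $f_j=d\eta_j$. If some $w_j=0$, then $f_j=|C_j|$ is a nonzero constant. In this case the complex is exact and the set of monomials is empty. From now on all $w_j$ are positive.

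Let $\xi\in\F^n$ with $\xi_j\ne0$ for some $j$, and put $\xi_0=0$. Let $C$ be the component of $j$ in the subgraph induced on $\{i:\xi_i=\xi_j\}$. Let $\rho$ be the product of the forms $x_l-x_i$ over all edges with $l\in C$, $i\notin C$. The element $\rho\sum_{l\in C}e_l$ lies in $D(\Gamma)$, and its differential $|C|\rho$ does not vanish at $\xi$. So the origin is the only common zero of the homogeneous polynomials $f_1,\dots,f_n$. They therefore form a regular sequence, and $D(\Gamma)$ is a resolution of $Q=S/(f_1,\dots,f_n)$.

To find a basis of $Q$, we pass to $X=(\mathbb{P}^1)^n$. Let $Z_{ij}\subset X$ be the divisor $x_i=x_j$; in particular $Z_{0j}$ is the divisor $x_j=0$. Let $\cD\subset\cO_X\otimes\Lambda$ be the sheaf of sections $\omega$ such that $(\partial_i-\partial_j)\omega$ vanishes on $Z_{ij}$ for every edge $\{i,j\}$. On the chart $\mathbb{A}^n$ it is the sheaf associated with $D(\Gamma)$.

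For $\lambda\in\F$, the map $x\mapsto x/(1-\lambda x)$, applied to all coordinates, preserves the origin and all $Z_{ij}$. Hence it preserves the complex $(\cD,d)$. The images of $\mathbb{A}^n$ under these maps cover $X$. This has two consequences. First,
\[
0\longrightarrow\cD_n\longrightarrow\cdots\longrightarrow\cD_1\longrightarrow\cO_X\longrightarrow Q\longrightarrow0
\]
is exact, where $Q$ is regarded as a skyscraper sheaf at the origin. Second, by Lemma \ref{free}, the filtration of $\cD_k$ by lowest terms has the quotients
\[
\cO_X(-Z_T),\qquad Z_T=\sum_{j\in T}\sum_{i\in N(j)}Z_{ij},\qquad|T|=k.
\]

Let $\cL$ be the sheaf of functions with poles of order at most $w_j-1$ along $x_j=\infty$, for each $j$. Suppose that $T\ne\emptyset$, and let $j$ be the last vertex of $T$. Then $j$ belongs to no $N(j')$ with $j'\in T$, so $Z_T$ has degree $w_j$ on the $j$th factor of $X$. Thus $\cL(-Z_T)$ has degree $-1$ on that factor. By the K\"unneth formula, all its cohomology groups vanish.

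It follows that the sheaves $\cD_k\otimes\cL$ with $k\ge1$ have zero cohomology in all degrees. The same is then true of the kernel of $\cL\to Q$, which they resolve. Hence $H^0(X,\cL)\to Q$ is an isomorphism. The monomials in the statement are a basis of $H^0(X,\cL)$.
\end{proof}

\section{\bf A filtering basis of the complex $K_*$}\label{basis}

Every $\omega\in R_B\otimes\Lambda_B$ is uniquely a sum $\sum_\beta m_\beta\,\omega_\beta$ with $\omega_\beta\in S_B\otimes\Lambda_B$.

\begin{definition}
Let $\alpha$ be a marked sequence on $B$. Denote by $K_{\tlq\alpha}$ and $K_{\tl\alpha}$ the sets of $\omega\in K(B)$ that involve only the $m_\beta$ with $\beta\tlq\alpha$ and $\beta\tl\alpha$, respectively. Put
\[
G_\alpha:=\{\omega_\alpha:\ \omega\in K_{\tlq\alpha}\}\subset S_B\otimes\Lambda_B.
\]
\end{definition}

These are finitely generated $S_B$-modules. The operator $d$ acts on each coefficient $\omega_\beta$ separately, so we have an exact sequence of complexes
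\begin{equation}\label{ses}
0\longrightarrow K_{\tl\alpha}\longrightarrow K_{\tlq\alpha}\longrightarrow G_\alpha\longrightarrow0.
\end{equation}

\begin{lemma}\label{incl}
For all $B$ and $\alpha$ we have $G_\alpha\subset D(\Gamma_\alpha)$.
\end{lemma}

\begin{proof}
Let $\omega\in K_{\tlq\alpha}$, and let $i,j,\sigma$ be as in Lemma \ref{edge}. The kernel of $\sigma$ is $\p_{ij}$. Therefore
\[
\sum_{\beta\tlq\alpha}\sigma(m_\beta)\,\sigma\bigl((\partial_i-\partial_j)\omega_\beta\bigr)=0.
\]
Each $\sigma(m_\beta)$ is zero or, up to sign, a monomial in $y$ and $\theta$. By Lemma \ref{edge}, the nonzero monomial $\sigma(m_\alpha)$ arises only from $\beta=\alpha$. Hence $(\partial_i-\partial_j)\omega_\alpha$ vanishes at $x_j=x_i$.
\end{proof}

\begin{lemma}\label{three}
If $|B|\le3$, then $G_\alpha=D(\Gamma_\alpha)$ for every marked sequence $\alpha$ on $B$.
\end{lemma}

\begin{proof}
By \eqref{ses} we have $\Hilb K(B)=\sum_\alpha t^{|a|}u^{|J|}\Hilb G_\alpha$. In view of Lemma \ref{incl}, it suffices to prove the identity
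\begin{equation}\label{identity}
\Hilb K(B)=\sum_\alpha t^{|a|}u^{|J|}\Hilb D(\Gamma_\alpha).
\end{equation}
We evaluate the right side by Lemmas \ref{free} and \ref{count}. If $0\notin B$, the first vertex of the ordering contributes the factor $(1+s)/(1-q)$, which together with $\kappa$ gives $c_B$. If $0\in B$, then $\kappa=c_B=1$. This settles the case $|B|=1$.

For $|B|=2$, the right side of \eqref{identity} divided by $c_B$ is
\[
\frac{(g-1)(1+s)+(1+qs)}{1-q}=h+(h-1)s.
\]

For $|B|=3$, the numbers $|N(j)|$ of the second and third vertices are, up to order, $(0,0)$, $(0,1)$, $(1,1)$, $(1,2)$ when there are $0,1,2,3$ edges. So the right side of \eqref{identity} is $c_B(1-q)^{-2}$ times
\[
M_0(1+s)^2+M_1(1+s)(1+qs)+M_2(1+qs)^2+M_3(1+qs)(1+q^2s).
\]
The coefficients of $1$, $s$, $s^2$ in this expression are
\[
g^2,\qquad 2g^2-3g(1-q)+(1-q)^2,\qquad g^2-3g(1-q)+(2+q+t+u)(1-q)^2.
\]
In both cases the result agrees with Lemma \ref{smallK}.
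\end{proof}

We now return to $B=[0,n]$.

\begin{theorem}\label{filter}
For every marked sequence $\alpha$ we have $G_\alpha=D(\Gamma_\alpha)$. Thus $K$ has a basis over $S$ consisting of elements
\[
\varepsilon_{\alpha,T}=m_\alpha\,\eta_T+\sum_{\beta\tl\alpha}m_\beta\,\omega_\beta,\qquad T\subset[1,n],
\]
where $\eta_T$ is the element of Lemma \ref{free} for the graph $\Gamma_\alpha$.
\end{theorem}

\begin{proof}
We use induction with respect to $\tl$. By the induction hypothesis, \eqref{ses} and Lemma \ref{free}, the $S$-module $K_{\tl\alpha}$ is free. Put $E=D(\Gamma_\alpha)/G_\alpha$. We show that no prime ideal $\mathfrak{P}\subset S$ is associated to $E$; this implies $E=0$.

Suppose first that $\mathfrak{P}$ has height at most $2$. Call $i,j\in[0,n]$ equivalent if $x_i-x_j\in\mathfrak{P}$, and let $B_1,\dots,B_r$ be the classes. A class with $b$ elements gives $b-1$ independent linear forms in $\mathfrak{P}$. Hence all $|B_k|\le3$. Let $\rho$ be the product of the forms $x_i-x_j$ over the inequivalent pairs. Then $\rho\notin\mathfrak{P}$.

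Write $\alpha_k=\alpha|_{B_k}$. The conditions coming from edges inside different classes involve different factors of $S\otimes\Lambda=\bigotimes_k(S_{B_k}\otimes\Lambda_{B_k})$. So every element of $D(\Gamma_\alpha)$ is a sum of products $\gamma_1\cdots\gamma_r$, where $\gamma_k\in D(\Gamma_{\alpha_k})$ is homogeneous in $e$. By Lemma \ref{three}, $\gamma_k$ is the coefficient of $m_{\alpha_k}$ in some $\omega_k\in K_{\tlq\alpha_k}\subset K(B_k)$, also homogeneous in $e$.

Consider $\omega=\rho\,\omega_1\cdots\omega_r$. If $i,j\in B_k$, then $(\partial_i-\partial_j)\omega\in\p_{ij}\otimes\Lambda$, because $\omega_k\in K(B_k)$ and $\partial_i-\partial_j$ kills the other factors. If $i,j$ are inequivalent, the same inclusion holds because $\rho\in\p_{ij}$. Thus $\omega\in K$. By Lemma \ref{union}, $\omega\in K_{\tlq\alpha}$, and $\omega_\alpha=\pm\rho\,\gamma_1\cdots\gamma_r$. We conclude that $\rho E=0$, so $E_{\mathfrak{P}}=0$.

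Now suppose that $\mathfrak{P}$ has height at least $3$. All depths below are taken after localizing at $\mathfrak{P}$; free modules have depth at least $3$. For an exact sequence $0\to V'\to V\to V''\to0$ of finitely generated modules we have \cite[Proposition 1.2.9]{BH}
\begin{align*}
\depth V'&\ge\min(\depth V,\ \depth V''+1),\\
\depth V''&\ge\min(\depth V,\ \depth V'-1).
\end{align*}
By definition, $K_{\tlq\alpha}$ is the kernel of an $S$-linear map
\[
\bigoplus_{\beta\tlq\alpha}m_\beta\,(S\otimes\Lambda)\longrightarrow\bigoplus_{i<j}(R/\p_{ij})\otimes\Lambda.
\]
The source is free of finite rank, and $R/\p_{ij}$ is free over $S/(x_i-x_j)$. So the associated primes of the image have height $1$, and the image has depth at least $1$. The first inequality gives $\depth K_{\tlq\alpha}\ge2$.

Since $K_{\tl\alpha}$ is free, the second inequality applied to \eqref{ses} gives $\depth G_\alpha\ge2$. Since $D(\Gamma_\alpha)$ is free, the same inequality applied to $0\to G_\alpha\to D(\Gamma_\alpha)\to E\to0$ gives $\depth E\ge1$. Hence $\mathfrak{P}$ is not associated to $E$.

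Thus $G_\alpha=D(\Gamma_\alpha)$. Lifting the bases of Lemma \ref{free} along \eqref{ses}, we obtain the elements $\varepsilon_{\alpha,T}$.
\end{proof}

\section{\bf Computing the space $H_*(K)$}\label{homology}

\begin{theorem}\label{main}
Let $\F$ be a field of characteristic $0$ or greater than $n$. Then $H_k(K)=0$ for $k>0$. The monomials
\[
x_1^{b_1}\cdots x_n^{b_n}\,m_\alpha,\qquad\text{where $\alpha$ is dense and $0\le b_j<w_j(\alpha)$},
\]
that is, the monomials \eqref{HSbasis}, form a basis of $H_0(K)=\SDR_n$. In particular,
\begin{equation}\label{series}
\Hilb\SDR_n=\sum_{\langle a;J\rangle\ \mathrm{dense}}t^{|a|}\,u^{|J|}\prod_{j=1}^n[w_j]_q.
\end{equation}
One also obtains a basis if, for each $\alpha$, the numbers $w_j(\alpha)$ are replaced by the numbers $|N(j)|$ for any admissible ordering of $\Gamma_\alpha$.
\end{theorem}

\begin{proof}
By Theorem \ref{filter}, the third term of \eqref{ses} is the complex $D(\Gamma_\alpha)$. By Proposition \ref{box}, it has homology only in degree $0$. Induction with respect to $\tl$ shows that the same holds for $K_{\tlq\alpha}$, and that the sequence
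\begin{equation}\label{sesH}
0\longrightarrow H_0(K_{\tl\alpha})\longrightarrow H_0(K_{\tlq\alpha})\longrightarrow H_0(D(\Gamma_\alpha))\longrightarrow0
\end{equation}
is exact.

Since $K_0=R$, the monomial $x^bm_\alpha$ belongs to $K_{\tlq\alpha}$, and its image in $D(\Gamma_\alpha)$ is $x^b$. By Proposition \ref{box}, the $x^b$ with $0\le b_j<|N(j)|$ form a basis of the last term of \eqref{sesH}. For the standard ordering, such $b$ exist only if $\alpha$ is dense.

The complex $K$ is the increasing union of the $K_{\tlq\alpha}$, and homology commutes with such unions. It remains to apply Lemma \ref{H0} and formula \eqref{descent}.
\end{proof}

The sequences \eqref{sesH} also describe the structure of $\SDR_n$ over $S$.

\begin{corollary}
The $S$-submodules $\sum_{\beta\tlq\alpha}Sm_\beta\subset\SDR_n$ form a filtration. Its quotient at $\alpha$ is zero unless $\alpha$ is dense. For dense $\alpha$ it is the complete intersection $S/(f_1,\dots,f_n)$, where the $f_j$ are the polynomials of Proposition \ref{box} for the graph $\Gamma_\alpha$ and $\deg f_j=w_j(\alpha)$.
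\end{corollary}

For example, for $n=3$ there are $13$ dense marked sequences. They are listed below as permutations with the marked letters underlined.
\[
\begin{array}{c|c|c}
\tau&m_\alpha&(w_1,w_2,w_3)\\\hline
1\,2\,3&1&(3,2,1)\\
1\,2\,\ul{3}&\theta_3&(2,1,2)\\
1\,\ul{2}\,3&\theta_2&(2,1,1)\\
1\,\ul{2}\,\ul{3}&\theta_2\theta_3&(1,1,1)\\
3\,1\,2&y_3&(2,1,2)\\
3\,1\,\ul{2}&y_3\theta_2&(1,2,1)\\
3\,\ul{1}\,2&y_3\theta_1&(1,1,1)
\end{array}
\qquad\quad
\begin{array}{c|c|c}
\tau&m_\alpha&(w_1,w_2,w_3)\\\hline
2\,1\,3&y_2&(2,1,1)\\
2\,1\,\ul{3}&y_2\theta_3&(1,1,1)\\
2\,3\,1&y_2y_3&(1,2,1)\\
2\,\ul{3}\,1&y_2y_3\theta_3&(1,1,1)\\
1\,3\,2&y_1y_3&(1,1,1)\\
3\,2\,1&y_2y_3^2&(1,1,1)\\
&&
\end{array}
\]
The parts of degree $0$, $1$, $2$ in $\theta$ have dimensions $16$, $11$, $1$, so $\dim\SDR_3=28$.

\section{\bf On special cases of the basis}\label{special}

Taking $J=\emptyset$ in Theorem \ref{main}, we obtain the Carlsson--Oblomkov basis of the diagonal coinvariants. Formula \eqref{series} then becomes the Haglund--Loehr formula, whose value at $q=t=1$ is the number $(n+1)^{n-1}$ of parking functions \cite{HL}. So the argument above contains an elementary proof of Haiman's dimension theorem.

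Now take $a=0$. The unmarked vertices of $\Gamma_\alpha$ are then pairwise adjacent. We may therefore list them by increasing index, before the marked ones, and this ordering is admissible. It gives $|N(j)|=|[1,j]\smallsetminus J|$ for all $j$. The resulting basis of the superspace coinvariants is the Sagan--Swanson basis of \cite{ACKMR}.

\begin{remark}
Haglund and Sergel \cite{HS} showed that the right side of \eqref{series} is the Hilbert series of the valley side of the Delta conjecture. The valley Delta conjecture is proved in \cite{BGLQZ}. Hence \eqref{series} agrees with the Hilbert series predicted in \cite{Z}.
\end{remark}

\begin{remark}
The condition $n!\ne0$ is used only in Lemma \ref{H0} and Proposition \ref{box}. So Theorem \ref{filter} holds over every field. In particular, the ideal $\bigcap_{i<j}\p_{ij}\cong K_n$ is a free $S$-module in every characteristic; for characteristic $0$, compare \cite{H1,GH}.

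In Theorem \ref{main} some condition on the characteristic is necessary. For $n=2$ the monomials \eqref{HSbasis} are $1,x_1,y_2,\theta_2$. In characteristic $2$, every element of $I$ of degree $(1,1,0)$ has coefficient sum zero. Thus $x_1y_1\notin I$, and these four monomials do not span.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMMN}
Abe,~T., Maeno,~T., Murai,~S., Numata,~Y.,
Solomon--Terao algebra of hyperplane arrangements,
J. Math. Soc. Japan 71 (2019), 1027--1047.

\bibitem{ACKMR}
Angarone,~R., Commins,~P., Karn,~T., Murai,~S., Rhoades,~B.,
Superspace coinvariants and hyperplane arrangements,
Adv. Math., 2025.

\bibitem{BGLQZ}
Bai,~H., Gu,~F., Lin,~Z., Qiu,~D., Zhang,~M.,
A proof of the Theta conjecture,
\url{arXiv:2611.12451}, 2026.

\bibitem{BH}
Bruns,~W., Herzog,~J.,
{\em Cohen--Macaulay rings},
Cambridge University Press, 1993.

\bibitem{CM}
Carlsson,~E., Mellit,~A.,
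A proof of the shuffle conjecture,
J. Amer. Math. Soc. 31 (2018), 661--697.

\bibitem{CO}
Carlsson,~E., Oblomkov,~A.,
Affine Schubert calculus and double coinvariants,
\url{arXiv:1801.09033}.

\bibitem{D}
Dotsenko,~V.,
Twisted logarithmic de Rham complexes and the rational hit conjecture,
\url{arXiv:2610.26028}, 2026.

\bibitem{GLM}
Gonz\'alez,~N., Lentfer,~J., Mularczyk,~H.,
Sign components of diagonal superspace coinvariants,
\url{arXiv:2609.23297}, 2026.

\bibitem{GH}
Gorsky,~E., Hogancamp,~M.,
Hilbert schemes and $y$-ification of Khovanov--Rozansky homology,
Geom. Topol. 26 (2022), 587--678.

\bibitem{HL}
Haglund,~J., Loehr,~N.,
A conjectured combinatorial formula for the Hilbert series for diagonal harmonics,
Discrete Math. 298 (2005), 189--204.

\bibitem{HRW}
Haglund,~J., Remmel,~J.~B., Wilson,~A.~T.,
The Delta conjecture,
Trans. Amer. Math. Soc. 370 (2018), 4029--4057.

\bibitem{HS}
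Haglund,~J., Sergel,~E.,
Schedules and the Delta conjecture,
Ann. Comb. 25 (2021), 1--31.

\bibitem{H1}
Haiman,~M.,
Hilbert schemes, polygraphs and the Macdonald positivity conjecture,
J. Amer. Math. Soc. 14 (2001), 941--1006.

\bibitem{H2}
Haiman,~M.,
Vanishing theorems and character formulas for the Hilbert scheme of points in the plane,
Invent. Math. 149 (2002), 371--407.

\bibitem{Ho}
Horrocks,~G.,
Vector bundles on the punctured spectrum of a local ring,
Proc. London Math. Soc. (3) 14 (1964), 689--713.

\bibitem{K}
Kivinen,~O.,
Unramified affine Springer fibers and isospectral Hilbert schemes,
Selecta Math. 26 (2020).

\bibitem{RW}
Rhoades,~B., Wilson,~A.~T.,
The Hilbert series of the superspace coinvariant ring,
Forum Math. Pi 12 (2024).

\bibitem{SS}
Sagan,~B., Swanson,~J.,
$q$-Stirling numbers in type $B$,
European J. Combin. 118 (2024).

\bibitem{ST}
Solomon,~L., Terao,~H.,
A formula for the characteristic polynomial of an arrangement,
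Adv. Math. 64 (1987), 305--325.

\bibitem{SuT}
Suyama,~D., Tsujie,~S.,
Vertex-weighted graphs and freeness of $\psi$-graphical arrangements,
Discrete Comput. Geom. 61 (2019), 185--197.

\bibitem{W93}
Weinstein,~F.~V.,
Filtering bases: a tool to compute cohomologies of abstract subalgebras of the Witt algebra,
Adv. Soviet Math. 17, Amer. Math. Soc., 1993, 155--216.

\bibitem{W}
Weinstein,~F.~V.,
Cohomology of Lie algebras of polynomial vector fields on the line over fields of characteristic $2$,
arXiv preprint, 2016.

\bibitem{Y}
Yoshinaga,~M.,
Characterization of a free arrangement and conjecture of Edelman and Reiner,
Invent. Math. 157 (2004), 449--454.

\bibitem{Z}
Zabrocki,~M.,
A module for the Delta conjecture,
\url{arXiv:1902.08966}, 2019.

\end{thebibliography}
\end{document}
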